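\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\fb}{\mathfrak b}
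\newcommand{\hA}{\hat A}
\newcommand{\hc}{\hat c}
\newcommand{\hf}{\hat f}
\newcommand{\eps}{\varepsilon}

\title[Quasi-$F$-split varieties are almost of Calabi--Yau type]{Quasi-$F$-split varieties are of Calabi--Yau type up to a small ample divisor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14G17, 14E30, 14B05, 13A35}
\keywords{quasi-$F$-splittings, complements, log canonical singularities, valuations}

\begin{document}

\begin{abstract}
We prove that quasi-$F$-splitting bounds the singularities of anticanonical linear systems, in every dimension and every positive characteristic:
\begin{enumerate}
\item on a smooth projective quasi-$F$-split variety $X$, every ample $\bQ$-divisor is $\bQ$-linearly equivalent to $K_X+B$ for some klt pair $(X,B)$;
\item every normal quasi-$F$-split singularity, $\bQ$-Gorenstein or not, has non-negative log discrepancies in the asymptotic sense of de Fernex and Hacon.
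\end{enumerate}
Resolution of singularities is not used.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

A Frobenius splitting of a normal variety $X$ is a section of $\cO_X((1-p)K_X)$, and its divisor, divided by $p-1$, makes $X$ a log canonical Calabi--Yau pair \cite{HW,SS}. Yobuko's quasi-$F$-splittings \cite{Yob} exist on many more varieties and retain several cohomological consequences of $F$-splittings \cite{KTT1,TWY}. They are maps on Witt vectors, however, and only their last non-zero component is a section of a line bundle. The divisor of that section need not be log canonical. It is therefore unclear whether a quasi-$F$-split variety, even a smooth one, carries any mildly singular boundary close to $-K_X$. We show that it does.

\begin{thmx}\label{A}
Let $X$ be a smooth projective quasi-$F$-split variety over an algebraically closed field of characteristic $p>0$. For every ample $\bQ$-divisor $H$ there is an effective $\bQ$-divisor $B$ such that $(X,B)$ is klt and $K_X+B\sim_\bQ H$.
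\end{thmx}

We deduce this from a local statement about the cone over $X$, which is rarely $\bQ$-Gorenstein and need not be Cohen--Macaulay. A $\bQ$-divisor is called \emph{standard} if its coefficients have the form $1-1/m$ with $m\in\bZ_{>0}$.

\begin{thmx}\label{B}
Let $(X,\Delta)$ be a quasi-$F$-split pair with $\Delta$ standard. Assume that either
\begin{enumerate}
\item $X$ is the spectrum of an $F$-finite Noetherian normal domain, and $H=0$; or
\item $X$ is a normal projective variety over an $F$-finite field, and $H$ is an ample $\bQ$-divisor.
\end{enumerate}
Then for every prime divisor $E$ over $X$, the discrepancies satisfy
\[
\sup\{\,a(E,X,\Delta+B) \mid B\geq0,\ K_X+\Delta+B\sim_\bQ H\,\}\geq-1 .
\]
\end{thmx}

In case (1), the supremum is the limiting discrepancy introduced in \cite{dFH}; see also \cite{BdFF}.

The closest earlier results assume that the canonical class is at least numerically $\bQ$-Cartier. Sato, Takagi and Yoshikawa proved that numerically $\bQ$-Gorenstein singularities which are quasi-$F^e$-split for \emph{all} $e$ are numerically log canonical \cite[Theorem A]{STY}. For Gorenstein rings this hypothesis follows from quasi-$F$-splitting \cite[Theorem H]{KTT3}, but Baudin showed that in general it does not \cite[Theorem B]{Bau}. His \cite[Theorem D]{Bau}, which is the starting point of this paper, treats quasi-$F^e$-pure singularities whose index is not divisible by $p^{e+1}$, assuming that an index cover has a log resolution. When $K_X+\Delta$ is (numerically) $\bQ$-Cartier, the (numerical) pullback of $B$ is effective. Theorem \ref{B} then specializes to the statement that $(X,\Delta)$ is (numerically) log canonical, with $e=1$ and no condition on the index or on resolutions. Our proof is independent of these results.

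\begin{rem}
Some restriction on the coefficients is needed. If $\Delta$ is $1/(p+1)$ times the sum of $2p+3$ lines through the origin of $\mathbb A^2$, then $\lfloor p\Delta\rfloor=0$, so the pair is quasi-$F$-split, and it is not log canonical. We do not prove that one can take $H=0$ in the projective case. Whether quasi-$F$-split varieties are of Calabi--Yau type in the strict sense is left open.
\end{rem}

\subsection{The method and its sources}

Suppose that the first component of a quasi-$F$-splitting has a much larger pole along a valuation than the other components. Near that valuation it is then approximated by a rational function (Section \ref{S3}). We show that a suitable extremal valuation can be moved so that the pole order of this function grows by $t$, while the log discrepancy grows by at most $(1+\eps)t$ (Section \ref{S4}). This contradicts extremality, and bounds the components one after the other (Section \ref{S5}).

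The valuations that occur need not be divisorial, and we use Canton's log discrepancy \cite{Can}, whose definition comes from an observation of Cascini, Musta\c t\u a and Schwede. Section \ref{S3} is in the spirit of Temkin's K\"ahler seminorm \cite{Tem}. The function $\rho$ below is a nef envelope as in \cite{BdFF}. Moving a valuation by changing a filtration is modeled on the geodesics of \cite{XZ}, with a direct Frobenius computation in place of the summation formula for multiplier ideals. Lemma \ref{max} is an analogue of Rossi's local maximum modulus principle.

\section{Notations and definitions}

For a $\bQ$-divisor $\Gamma$ on a normal integral scheme $X$ of characteristic $p$, the sheaf $W_n\cO_X(\Gamma)$ consists of the Witt vectors $(z_0,\dots,z_{n-1})$ of rational functions with $\dv z_i+p^i\Gamma\geq0$.

\begin{defn}[\cite{Yob,KTT1}]
A pair $(X,\Delta)$ with $\lfloor\Delta\rfloor=0$ is \emph{quasi-$F$-split} if for some $n$ there is a $W_n\cO_X$-linear map $\varphi\colon F_*W_n\cO_X(p\Delta)\to\cO_X$ with $\varphi(1)=1$.
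\end{defn}

Until Corollary \ref{corB}, $X=\Spec R$ is as in Theorem \ref{B}(1), $\dim X>0$, and $\Delta$ is standard. Let $K$ be the fraction field of $R$, with $[K:K^p]=p^d$. We write $q=p^e$ with $e\ge1$, and $s^+=\max(s,0)$. Fix $0\neq\omega\in\Omega^d_K$ with $\dv\omega\leq0$ and set $K_X=\dv\omega$. Up to torsion this is the canonical class given by duality, and it yields the same discrepancies. If $C$ is the Cartier operator, then $\Tr(z)=C(z\omega)/\omega$ is a non-zero $p^{-1}$-linear map on $K$ that preserves $R$. We fix $0\neq c\in R$ such that:
\begin{itemize}
\item[(c1)] $R_c$ has a $p$-basis consisting of units, $\omega$ generates $\Omega^d_{R_c}$, and $\dv c\geq\pm(K_X+\Delta)$;
\item[(c2)] for each $0\ne z\in R$ there is $e\geq1$ with $c\in\Tr^e(zR)$;
\item[(c3)] there are finitely many $r_i,r_i'\in R$ with $cz=\sum_i\Tr(zr_i)^pr_i'$ for all $z\in K$.
\end{itemize}
Condition (c2) is the existence of test elements \cite[Proposition 3.21]{Sch}. For (c3), clear denominators in a pair of dual bases of $K/K^p$.

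A \emph{semivaluation} on a domain is a map $v$ to $[0,\infty]$ with $v(0)=\infty$, $v(1)=0$, $v(ab)=v(a)+v(b)$ and $v(a+b)\geq\min(v(a),v(b))$. It is a \emph{valuation} if it is finite on non-zero elements. Semivaluations form a compact space under pointwise convergence. The value of an ideal or module is the infimum of the values of its elements. For a valuation $v$ on $R$, following \cite{Can}, set
\[
A(v)=\sup\{\,v(b)/(p-1)\mid b\in K,\ \Tr(b)=1\,\}.
\]
This function is lower semicontinuous.

\begin{lem}\label{basic}
Let $v$ be a semivaluation on $R$ with $v(c)<\infty$.
\begin{enumerate}
\item If $v$ is a valuation, then $\sup_{z\in K^*}(v(z)-qv(\Tr^ez))=(q-1)A(v)$, and $A(v)\geq-2v(c)$.
\item For $a\in\bR$, $v$ is a valuation with $A(v)\leq a$ if and only if $v(z)\leq pv(\Tr z)+(p-1)a$ for all $z\in R$. In particular the sets $\{v(c)\leq a,\ A\leq a\}$ are compact.
\item For $z\in R_c$ there is $r\in R$ with $v(\Tr^e(zr))\leq v(z)/q+v(c)$.
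\end{enumerate}
\end{lem}
\begin{proof}
For $e=1$, the equality in (1) follows by taking $b=z/\Tr(z)^p$. Iterating gives $\leq$ for all $e$, and $\Tr^e(b^{(q-1)/(p-1)})=1$ gives $\geq$. The lower bound follows from (c2) with $z=1$. The inequalities in (2), iterated and combined with (c2), force $v(z)<\infty$ for $z\neq0$, and they then extend to $K$. For (3), apply (c3) $e$ times.
\end{proof}

Let $x=(x_1,\dots,x_d)$ be a $p$-basis of $K$, and write $\dlog x_1\wedge\dots\wedge\dlog x_d=J_x\omega$. The map $\Tr_x(z)=\Tr(J_xz)/J_x$ sends $\sum a_I^px^I$ to $a_0$. We call $D_x(v)=A(v)+v(J_x)$ the \emph{defect} of $x$ at $v$. It is the function $A$ associated with $\Tr_x$, so it is non-negative. For a power $Q$ of $p$, Lemma \ref{basic}(1) shows that the expansion $z=\sum_{0\leq I_j<Q}a_I^Qx^I$ satisfies
\begin{equation}\label{orth}
v(a_I^Qx^I)\geq v(z)-(Q-1)D_x(v).
\end{equation}
The defect vanishes if the monomials $x^I$ are orthogonal over $K^p$. Hence $A(\ord_E)=\ord_E(\omega)+1$ for a prime divisor $E$ over $X$.

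\begin{lem}\label{pbasis}
If $A(w)<\infty$, then $K$ has $p$-bases of arbitrarily small defect at $w$.
\end{lem}
\begin{proof}
Fix $\eps>0$. All $K^p$-linear functionals on $K$ are continuous, so a proper subfield $L\supseteq K^p$ is not dense. We can thus find $x\in K\setminus L$ with $w(x-a)\leq w(x)+\eps$ for all $a\in L$. Let $\zeta$ be algebraic of degree $<p$ over the completion $\widehat L$. Since $x^p\in L$, all conjugates of $\zeta$ are at the same distance from $x$. Their average lies in $\widehat L$, so $w(x-\zeta)\leq\min(w(x),w(\zeta))+\eps$. Factoring polynomials of degree $<p$ and using Gauss's lemma, we get
\[
w\Big(\sum_{i<p}a_ix^i\Big)\leq\min_iw(a_ix^i)+(p-1)\eps\qquad(a_i\in L).
\]
Starting from $L=K^p$, we obtain in $d$ steps a $p$-basis of defect at most $d\eps$.
\end{proof}

\section{Maps on Witt vectors near a valuation}\label{S3}

In this section all valuations satisfy $A(v)<\infty$. A \emph{functional of type $(n,e)$} is an additive map $\varphi\colon W_nK\to K$ with $\varphi([a]^qz)=a\varphi(z)$. Then $\varphi V$ has type $(n-1,e+1)$. Put $v(z)=\min_iv(z_i)/p^i$ and
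\[
f_\varphi(v)=\sup_{z\neq0}\big(v(z)-qv(\varphi(z))\big)-qA(v).
\]
We have $f_{\varphi\pm\psi}\leq\max(f_\varphi,f_\psi)$. For $\sigma\in K$, the functional $\varphi_\sigma(z)=\Tr^e(\sigma z_0)$ has $f_{\varphi_\sigma}(v)=-v(\sigma)-A(v)$. Our goal is to approximate $\varphi$ locally by some $\varphi_\sigma$.

Fix a $p$-basis $x$. Let $\partial_j^{[k]}$ be the coefficients of the Taylor homomorphism $K\to K[[s]]$ given by $x_j\mapsto x_j(1+s)$, and let $\partial_j=\partial_j^{[1]}$. For $k<Q$, the operator $\partial_j^{[k]}$ multiplies $a_I^Qx^I$ by $\binom{I_j}k$. We say that $v$ is \emph{$\eps$-bounded} if $v(a_I^Qx^I)\geq-Q\eps$ in the expansions of all elements of $R$, for all $Q$.

\begin{lem}\label{taylor}
Let $v$ be $\eps$-bounded and $D=D_x(v)$. Then $v(\partial_j^{[k]}z)\geq v(z)-k\max(D,p\eps)$ for all $z\in K$.
\end{lem}
\begin{proof}
The elements $z\neq0$ satisfying these inequalities form a multiplicative group, so we may assume $z\in R$. Then $v(\partial_j^{[k]}z)\geq-pk\eps$. For $r>\max(D,p\eps)$, the minimum of $v(\partial_j^{[k]}z)+kr$ is therefore attained, say for the first time at $k_0$. Suppose $k_0>0$, and let $N=\lfloor(Q-1)/k_0\rfloor$. Multiplicativity of the Gauss norm and \eqref{orth} give
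\[
Nv(z)>v(\partial_j^{[Nk_0]}z^N)+Nk_0r\geq Nv(z)-(Q-1)D+(Q-k_0)r,
\]
which is false for large $Q$.
\end{proof}

For $1\leq i<n$ and $b\in K$, define a functional of type $(n,e)$ by
\[
\varphi_{i,j,b}(z)=\Tr^{e+i}\Big(J_x\,b\sum_{k=0}^iz_k^{p^{i-k}-1}\partial_jz_k\Big).
\]
It is additive because Serre's map $z\mapsto\sum z_k^{p^{i-k}-1}dz_k$ is additive \cite[\S7]{Ser}.

\begin{lem}\label{decay}
Let $v$ be $\eps$-bounded, $D=D_x(v)$, $Q=p^n$ and $\theta_0=1/(8Q)$. Then
\[
p^if_{\varphi_{i,j,b}}(v)\leq-B+p\eps-\theta_0D,\qquad\text{where }B=\min_{0\le k<Q}v(\partial_j^{[k]}b).
\]
\end{lem}
\begin{proof}
Let $N=\sup_{z\neq0}(-v(\partial_jz/z))$. Logarithmic forms are fixed by $C$, so $\partial_jz/z$ is fixed by $\Tr_x$, and $N\leq D$. Lemma \ref{basic}(1) gives, for every $b$,
\begin{equation}\label{crude}
p^if_{\varphi_{i,j,b}}(v)\leq-v(b)+N-D\leq-v(b).
\end{equation}
We may therefore assume $D>p\eps$, and that $v(\partial_jz/z)<-(1-\theta_0)D$ for some $z$.

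The Taylor series of $z$ is $z(1+h(s))$. By Lemma \ref{taylor}, the $k$-th coefficient of $h$ has value $\geq-kD$. By induction on $k$, the $k$-th coefficient of the compositional inverse $g(u)$ of $h$ has value $\geq D-(2k-1)\theta_0D$. This is at least $3D/4$ for $k<Q$.

Let $x'$ be $x$ with $x_j$ removed. Then $(z,x')$ is a $p$-basis, so $b=\sum_{r<Q}b_rz^r$ with $b_r\in K^Q(x')$. Substituting $s=g(u)$ in the Taylor series of $b$ gives
\[
\sum_rb_rz^r(1+u)^r\equiv\sum_k\partial_j^{[k]}(b)\,g(u)^k\pmod{u^Q}.
\]
Comparing the coefficients of $u^{Q-1},\dots,u$ in turn, we find $v(b-b_0)\geq B+3D/4$.

By \eqref{crude}, it remains to see that $\varphi_{i,j,b_0}=0$. Let $\beta=b_0\bigwedge_{k\neq j}\dlog x_k$. The forms $C^r\beta$ are defined and closed for $r<n$. Hence $C^r(y^{p^r}\dlog y\wedge\beta)=dy\wedge C^r\beta$ is exact for $r\leq i$, and one more application of $C$ kills it.
\end{proof}

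\begin{prop}\label{local}
Let $\varphi$ be a functional of type $(n,e)$. For all sufficiently small $\theta>0$, the following hold.
\begin{enumerate}
\item If $\varphi(W_nR_c)\subseteq R_c$, there is a constant $M$ such that $f_\varphi(v)\leq Mv(c)-\theta A(v)$ for all $v$.
\item For every $w$ and $\eps>0$ there is $\sigma\in K$ such that all $v$ near $w$ satisfy
\[
f_{\varphi-\varphi_\sigma}(v)\leq f_{\varphi V}(w)/p-\theta\,(A(v)-A(w))^++\eps .
\]
\end{enumerate}
\end{prop}
\begin{proof}
Fix a $p$-basis $x$, and suppose $i=n-1\geq1$. Write $\varphi(V^i[z])=\Tr^{e+i}(J_xsz)$. This map kills $K^p$, because $V^i[z^p]=pV^{i-1}[z]$. Hence $s=\sum_{I\neq0}s_I^px^I$. For each $I$ choose $j$ with $I_j\neq0$ and put $b=-s_I^px^I/I_j$. By integration by parts, subtracting these $\varphi_{i,j,b}$ from $\varphi$ leaves a functional that factors through $W_{n-1}K$. Continuing in this way, we write $\varphi$ as $\varphi_\sigma$ plus finitely many terms $\varphi_{i,j,b}$.

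For (1), use the $p$-basis of (c1). Then $\sigma$ and all the $\partial_j^{[k]}b$ lie in $R_c$. The coefficients $a_I$ of the elements of $R$ all lie in one module $c^{-N}R$, since $\Tr$ preserves $R$. So every $v$ is $M'v(c)$-bounded for a fixed $M'$. The claim follows from Lemmas \ref{decay} and \ref{basic}(1).

For (2), choose $x$ with $D_x(w)<\eps'$, where $\eps'$ is small. In the first step above we have $(-w(s)-D_x(w))/p^i\leq f_{\varphi V}(w)/p$. By \eqref{orth}, \eqref{crude} and descending induction on $i$, all terms satisfy
\[
-p^{-i}\min_{k<p^n}w(\partial_j^{[k]}b)\leq f_{\varphi V}(w)/p+2np^n\eps' .
\]
The left side is continuous in $w$, and $D_x(v)\geq(A(v)-A(w)-\eps')^+$ near $w$. By Lemma \ref{decay}, it suffices to check that all $v$ near $w$ are $3\eps'$-bounded. As before, the coefficients $a_I$ of the elements of $R$ lie in a finitely generated submodule of $K$. Cut $[0,1]^d$ into finitely many small cubes. For each cube, the $a_I$ with $I/Q$ in that cube generate a module, which is generated by finitely many of them. These generators satisfy $w(a_I)+w(x^I)/Q\geq-\eps'$ by \eqref{orth}, and we conclude by continuity.
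\end{proof}

\section{Moving valuations}\label{S4}

\subsection{The anticanonical algebra}

Let $M_j=\{x\in K\mid\dv x\geq j(K_X+\Delta)\}$ and
\[
S=\bigoplus_{j\geq0}M_jT_1^j\subseteq R_c[T_1],\qquad \hc=c^2T_1\in S.
\]
The ring $S$ need not be Noetherian. For a semivaluation $v$ on $R$ with $v(c)<\infty$, put $m(v)=\inf_{j\geq1}v(M_j)/j\leq v(c)$. A \emph{triple} $\xi=(v,\ell,\tau)$, with $\ell,\tau\in\bR$, takes values on $R_c[T_1^{\pm1},T_2^{\pm1}]$ by the rule
\[
\xi\Big(\sum x_{j\mu}T_1^jT_2^\mu\Big)=\min\big(v(x_{j\mu})-j\ell-\mu\tau\big).
\]
We write $\deg_1,\deg_2$ for the two degrees, and omit $\tau$ when it plays no role. Set $\hA(\xi)=A(v)-\ell$, and $\hA(\xi)=\infty$ if $v$ is not a valuation. A pair $(v,\ell)$ is non-negative on $S$ if and only if $\ell\leq m(v)$. In that case $\xi(\hc)\geq v(c)\geq\ell$. Define
\begin{gather*}
\cV=\{(v,\ell)\mid\ell\leq m(v),\ \hA<\infty\},\qquad\Theta=\{\xi\in\cV\mid\hA(\xi)\leq0\},\\
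G^\mu=\{b\in S\mid\xi(b)\geq\mu\,\xi(\hc)\text{ for all }\xi\in\Theta\},\qquad\rho(\xi)=\inf_{\mu>0}\xi(G^\mu)/\mu .
\end{gather*}
For $\ell\le m(v)$ we have $0\leq\rho(\xi)\leq\xi(\hc)$, and $\rho(\xi)=\xi(\hc)$ on $\Theta$. The function $\rho$ is upper semicontinuous. It is concave in $\ell$, hence continuous in $\ell$ for fixed $v$.

Fix $\lambda\geq0$ and consider the integrally closed ring
\[
\cR=\bigoplus_{\mu\in\bZ_{\geq0}}G^{\lambda\mu}T_2^\mu,\qquad g_0=\hc\cdot\hc^{\lceil\lambda\rceil}T_2\in\cR .
\]
Let $\cX$ be the compact space of semivaluations on $\cR$ whose value on an element is the minimum of the values on its homogeneous components. Every semivaluation on $\cR$ agrees on homogeneous elements with a point of $\cX$. The points of $\cX$ with $\xi(g_0)<\infty$ are the triples with $\ell\leq m(v)$ and $\tau\leq\lambda\rho(\xi)$. For these we set
\[
\gap(\xi)=\lambda\rho(\xi)-\tau=\inf\{\xi(b)/\deg_2b\mid b\in\cR\text{ homogeneous},\ \deg_2b>0\}.
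\]

Call \emph{divisorial} the multiples of $(\mathrm{triv},-1,0)$, of $(\mathrm{triv},0,-1)$, and of $(\ord_P,\ord_P(K_X+\Delta),0)$ for prime divisors $P\subset X$. A point is \emph{essential} if it is divisorial, or if $\lambda>0$ and it has the form $(\xi,\lambda\xi(\hc))$ with $\xi\in\Theta$. The essential points cut out $\cR$ inside $K[T_1^{\pm1},T_2^{\pm1}]$.

Extend $\Tr$ by $\Tr(xT_1^jT_2^\mu)=\Tr(x)T_1^{(j+1)/p-1}T_2^{\mu/p}$, where terms with non-integral exponents are zero. By Lemma \ref{basic}(1),
\begin{equation}\label{tr}
\xi(\Tr^eb)\geq\xi(b)/q-(1-1/q)\hA(\xi).
\end{equation}
If $\Delta$ has coefficient $1-1/k$ along $P$, the corresponding divisorial point has $\hA=1/k$ and takes values in $\frac1k\bZ$. So \eqref{tr} shows that $\Tr(\cR)\subseteq\cR$.

\subsection{Gluing}

\begin{lem}\label{cousin}
Let $I,J,\fb$ be non-zero ideals of an excellent normal domain $\cR'$. For all large $k$ the following holds. Let $z$ be a rational function with $\xi(z)\geq k\,\xi(\fb(I+J))$ for all valuations $\xi$ on $\cR'$ with $\xi(I)=\xi(J)$. Then there is a rational function $x$ such that
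\[
\xi(x-z)\geq k\,\xi(\fb)\ \text{ if }\xi(I)\leq\xi(J),\qquad\xi(x)\geq k\,\xi(\fb)\ \text{ if }\xi(I)\geq\xi(J).
\]
\end{lem}
\begin{proof}
The normalized blowup $Y$ of $\fb(I+J)$ is covered by the open sets $U_1$ and $U_2$ on which $I$ and $J$, respectively, generate $(I+J)\cO_Y$. By normality, $z$ is a section of $\cO_Y(k)=(\fb(I+J))^k\cO_Y$ over $U_1\cap U_2$. For large $k$ we have $H^1(Y,\cO_Y(k))=0$, so $z=z_1+z_2$ with $z_i\in\Gamma(U_i,\cO_Y(k))$. Take $x=z_2$.
\end{proof}

We apply this to finitely generated normal $R$-subalgebras $\cR'\subseteq\cR$ with the same fraction field. The ring $\cR$ is their directed union.

\begin{lem}\label{max}
Let $g_1,\dots,g_r\in\cR$ be non-zero and homogeneous, let $g=g_0g_1\cdots g_r$, and let $\cX_g=\{\xi\in\cX\mid\xi(g)=1\}$. Let $\zeta$ be a real linear combination of the functions $\xi\mapsto\xi(g_i)$ on $\cX_g$. If a compact, relatively open subset $P$ of $\{\zeta\leq0\}$ contains a valuation $w$, then it contains an essential point.
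\end{lem}
\begin{proof}
Suppose not. By Lemma \ref{basic}(2), the essential points form a closed subset of $\cX_g$. Choose an open neighborhood $U$ of $P$ that avoids them and has $U\cap\{\zeta\leq0\}=P$. Consider the functions $\xi(I)-\xi(J)$, where $I,J$ are finitely generated homogeneous ideals containing a power of $g$. Their rational multiples form a lattice that contains $\bQ$ and separates points. By the Stone--Weierstrass theorem, one such function $\pi=\xi(I)-\xi(J)$ is negative on $P$ and positive outside $U$.

We have $\zeta>0$ on the compact set $\{\pi=0\}$. Approximating a large multiple of $\zeta-\eps\xi(g)$ for small $\eps$, we find a Laurent monomial $z$ in the $g_i$ with $w(z)<0$ and $\xi(z)>\xi(I+J)$ on $\{\pi=0\}$. If $\cR'$ is large enough, every valuation on $\cR'$ with $\xi(I)=\xi(J)$ satisfies $\xi(z)\geq\xi(I+J)$. Indeed, this is trivial if $\xi(g)=0$, and counterexamples normalized by $\xi(g)=1$ would accumulate at a point of $\{\pi=0\}$.

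Apply Lemma \ref{cousin} to $z^k$ with $\fb=(1)$. The resulting $x$ has $\xi(x)\geq0$ whenever $\xi(g)=0$ or $\xi(I)\geq\xi(J)$. This covers the essential points and the prime divisors of $K[T_1^{\pm1},T_2^{\pm1}]$, so $x\in\cR$. But $w(x)=w(z^k)<0$, a contradiction.
\end{proof}

\subsection{The moving proposition}

Let $\alpha\geq0$, and let $\Sigma\subseteq\cX$ be a non-empty set of triples with $\gap=0$, $\hA\leq\alpha$ and $\inf_\Sigma\xi(\hc)>0$. Put
\[
\ord(b)=\inf_{\xi\in\Sigma}\xi(b),\qquad\cH=\{\xi\in\cX\mid\xi\geq\ord\text{ on }\cR\}.
\]
The set $\cH$ is compact and contains $\overline\Sigma$. By \eqref{tr}, we have
\begin{equation}\label{stable}
\ord(\Tr^eb)\geq\ord(b)/q-\alpha .
\end{equation}
By Lemma \ref{basic}(2), the points of $\overline\Sigma$ with $\xi(\hc)<\infty$ are triples with $\hA\leq\alpha$.

\begin{lem}\label{near}
Let $\xi_0\in\cH$ be a triple and $\eps>0$. Every triple $\xi$ close enough to $\xi_0$ satisfies $\xi(b)\geq\ord(b)-\eps|b|$ for all non-zero homogeneous $b\in\cR$, where $|b|=\ord b+\deg_1b+\deg_2b$.
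\end{lem}
\begin{proof}
The case $|b|=0$ is clear. Fix a large $L$. After replacing $b$ by a power, choose $q$ with $L\leq|b|/q\leq pL$. Multiply $b$ by powers of $\hc^{\lceil\lambda\rceil}T_2$ and $cT_1$, with exponents $<q$, to make its degree congruent to $(-1,0)$ modulo $q$. Lemma \ref{basic}(3) then gives a homogeneous $b'\in\Tr^e(b\cR)$ with $\xi(b')\leq\xi(b)/q+M$. Here $M$ is independent of $b$, of $L$, and of $\xi$ near $\xi_0$.

The degree of $b'$ is bounded in terms of $L$, and $\ord b'\geq i:=\lfloor\ord(b)/q-\alpha\rfloor$. The elements of that degree with order $\geq i$ form a finitely generated $R$-module, and only finitely many such modules occur. Hence $\xi(b')\geq i-1$ for $\xi$ near $\xi_0$. This gives $\xi(b)\geq\ord(b)-(M+\alpha+2)|b|/L$.
\end{proof}

\begin{prop}\label{move}
Let $0\neq a\in\hc\cR$ be homogeneous. Assume that no minimizer $w$ of $a$ on $\overline\Sigma$ is essential. Assume also that each such $w$ has a neighborhood $U_w$ and a homogeneous $y_w\in K[T_1^{\pm1}]\,T_2$ with $\xi(y_w)=1$ on $\Sigma\cap U_w$. Then for every $\eps>0$ there are a minimizer $w$, a triple $\xi\in U_w\cap\cX$ and a homogeneous $b\in\cR$ such that $t=\xi(y_w)-\gap(\xi)-1$ satisfies
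\[
0<t<\eps,\qquad\hA(\xi)\leq\alpha+(1+\eps)t,\qquad\xi(b)<(1+t)\ord(b).
\]
\end{prop}

\begin{proof}
We may assume $\eps<1/2$, and it is enough to obtain $(1+2\eps)^3/(1-\eps)$ in place of $1+\eps$. We will use formal products of homogeneous elements with positive exponents in $\bZ_{(p)}$, whose values and degrees are defined by linearity.

\medskip\noindent\emph{Step 1. Reduction to one function $y$.}
Cover the minimizers by finitely many basic open sets. Each is defined by finitely many conditions $|\xi(g)-w(g)|<\eps_w$, with $g_0$ among the elements $g$, lies in $U_w$, and contains no essential point. List all these homogeneous elements, together with numerators and denominators of the $y_w$, as $g_1,\dots,g_r$.

Let $\cH_a$ be the set of minimizers of $a$ on $\cH$. The function $k\mapsto\min_{\cH_a}\sum k_i\xi(g_i)$ on $\bR_{>0}^r$ is finite and concave. Take a point $k$ where it is differentiable. At every point realizing this minimum, the vector $(\xi(g_i))_i$ equals the gradient. As $n\to\infty$, the minimizers on $\cH$ of $a^{n^2}\prod g_i^{\lfloor nk_i\rfloor}$ accumulate only at such points, and some accumulate at minimizers of $a$ on $\overline\Sigma$. So for large $n$ they all lie in a single member $U$ of the cover. Let $y$ be the corresponding function. By compactness, a high power $a_0$ of this element satisfies
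\begin{equation}\label{peak}
a_0y^{\pm1}\in\cR,\qquad\xi(a_0),\ \xi(a_0y^{\pm1})\geq o_0+2\ \text{ on }\cH\setminus U,
\end{equation}
where $o_0=\ord a_0$. Put $\chi_0(\xi)=\xi(a_0)-o_0$ and $h(\xi)=\xi(y)-1$.

We now fix constants. Let $\mu_*=\deg_2a_0+o_0+3$, $C_0=o_0+4\mu_*+10$, $N=8C_0/\eps$ and $\delta_i=\eps(\eps/(100C_0))^i$. Choose $i_0$ with $(1+\eps)^{i_0}>C_0$, and put $\eta=\delta_{i_0}/(3NC_0)$.

Since $\gap=0$ on $\Sigma$, there is a formal power $b_0$ with $o_0+2\leq\deg_2b_0\leq o_0+3$ such that $a_1=a_0b_0$ has order $o_1<o_0+\eta$. Thus $\mu_1=\deg_2a_1$ satisfies $o_1<\mu_1\leq\mu_*$. Put $\chi_1(\xi)=\xi(a_1)-o_1$. By \eqref{peak} we have $\ord(a_iy^{\pm1})\geq o_i\pm1$, so
\begin{equation}\label{lip}
|h|\leq\chi_0\quad\text{and}\quad|h|\leq\chi_1\quad\text{on }\cH .
\end{equation}
On the part of $\cH$ where $\chi_1<\infty$, define
\[
r(\xi)=\inf\{\xi(b)/\ord(b)\mid 0\ne b\in\cR\text{ homogeneous},\ \ord b>0\}\geq1,\qquad\chi=\chi_1+N(r-1)+N\gap .
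\]

\medskip\noindent\emph{Step 2. There is a point of $\cH$ with $0<h\leq3N\eta$ and $\chi\leq C_0h$.}
Let $P=\{\xi\in\cH\mid\chi_1=0\}$. This compact set lies in $U$ and meets $\overline\Sigma$, and on it $\xi(y)=1$ and $\xi(b_0)<\eta$. Apply Lemma \ref{max}, after rescaling, to $\zeta=\xi(a_1)-o_1\xi(y)$. We obtain triples $\xi=(v,\ell,\tau)\in\cX\setminus\cH$, arbitrarily close to a fixed point of $P$, with
\[
\xi(y)=1,\qquad\xi(a_1)\leq o_1,\qquad\xi(b_0)<\eta .
\]
Choose $\theta>0$ such that $\theta|\deg_1|\leq1/(3N)$ for each of $a_1$, $y$, $b_0$. For $0\leq u\leq u_0:=3N\eta$ set
\[
\xi_u'=\big(v,\ \ell-\theta u,\ \lambda\rho(v,\ell-\theta u)-u/N\big),\qquad\xi_u=\frac{1+u}{\xi'_u(y)}\,\xi'_u .
\]
This is a continuous path in $\cX$. Evaluating $b_0$ shows that the last coordinate of $\xi_u'$ is $\tau+s$ with $-u/N\leq s\leq2\eta-u/N$. Hence $1/2\leq\xi_u'(y)\leq1+4\eta$, and
\begin{equation}\label{path}
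\xi'_u(a_1)-o_1\xi_u'(y)\leq-(\mu_1-o_1)s+(1+o_1)u/(3N)\leq(\mu_1+1)u/N .
\end{equation}

The path starts outside $\cH$. Indeed, either it starts at $\xi$, or $s>0$ at $u=0$ and then \eqref{path} gives $\chi_1<0$ there. At $u=u_0$, all homogeneous $b\in\cR$ satisfy
\[
\xi_{u_0}(b)\geq\frac{1+3N\eta}{1+4\eta}\,\xi(b)+\theta u_0\deg_1b+\eta\deg_2b .
\]
So by Lemma \ref{near} we can choose $\xi$ such that the path ends in $\cH$.

Let $u>0$ be minimal with $\xi_u\in\cH$. The last two coordinates of $\xi'_u$ lie in the interior of the convex set $\{\ell\leq m(v),\ \tau\leq\lambda\rho(v,\ell)\}$. Hence $\xi_{u'}\geq(1-o(1))\xi_u$ on $\cR$ as $u'\to u$, and minimality forces $r(\xi_u)=1$. We also have $h(\xi_u)=u$ and $N\gap(\xi_u)\leq4u$. By \eqref{path}, $\chi_1(\xi_u)\leq(o_1+4\mu_1+4)u$. This proves Step 2.

\medskip\noindent\emph{Step 3. Choice of a scale.}
Let $\kappa_i=\sup\{h/\chi\mid0<\chi\leq\delta_i\}$. By \eqref{lip} and Step 2, $1/C_0\leq\kappa_i\leq1$ for $i\leq i_0$. So $\kappa_i\leq(1+\eps)\kappa_{i+1}$ for some $i<i_0$. Put $\delta=\delta_i$, choose $\kappa\in\bZ_{(p)}$ between $(1+\eps)\kappa_i$ and $(1+2\eps)\kappa_i$, and put $\beta=(\kappa-\kappa_i)\delta/4\geq25\delta_{i+1}$. Choose $\xi^*\in\cH$ with $0<\chi(\xi^*)\leq\delta_{i+1}$ such that $t_1=h(\xi^*)$ is at least $\kappa_i\chi(\xi^*)/(1+2\eps)$.

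Take $b_1$ and $b_2$ that almost compute $r(\xi^*)$ and $\gap(\xi^*)$. Take $\theta_1$ and $\theta_2$ slightly larger than $N/\ord b_1$ and $N/\deg_2b_2$. Set
\[
a_2=a_1b_1^{\theta_1}b_2^{\theta_2},\qquad o_2=o_1+\theta_1\ord b_1,\qquad\chi_2(\xi)=\xi(a_2)-o_2 .
\]
Then $\chi_2\geq\chi$ on $\cH$, $\kappa o_2\geq N/C_0>2$, and we can arrange that
\begin{equation}\label{scale}
\kappa\chi_2(\xi^*)\leq(1+2\eps)^3t_1,\qquad\chi_2(\xi^*)\leq 2\delta_{i+1}\le\beta/8 .
\end{equation}
On $\cH$, the function $\psi=\kappa\chi_2-h^+$ is $\geq0$ where $\chi_2\leq\delta$, and $\geq4\beta$ where $\chi_2=\delta$. Fix $n_0$ prime to $p$ that clears the denominators of the exponents in $a_2$ and $a_2^\kappa$.

\medskip\noindent\emph{Step 4. Approximation.}
Let $0<\eta'<1$. We claim that for all large multiples $n$ of $n_0$ and all $0\leq i\leq n$, there is $x_i\in\cR$ such that $z_i=a_2^{n\kappa}y^{-i}$ satisfies
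\begin{equation}\label{approx}
\ord x_i\geq n\kappa o_2-i-n\eta',\qquad\ord\big(a_0^n(z_i-x_i)\big)\geq no_0+n\kappa o_2-i+n\beta .
\end{equation}
Note that $a_0^nz_i\in\cR$ and that $\xi(z_i)\geq n\kappa o_2-i+n\psi(\xi)$.

Take a large subring $\cR'$, a large multiple $M$ of $n_0$, and put $m=M(o_2+\delta)$. Let $\fb_0\subseteq\cR'$ be generated by the elements $b^{\lceil m/\ord b\rceil}$, where $b$ runs through a large finite set of homogeneous elements of positive order. Then $\ord\fb_0\geq m$. As these data grow, valuations on $\cR'$ with $\xi(\fb_0)=m$ accumulate only in $\cH$. So we can choose the data such that these valuations have $\psi\geq-\eta'$ if $\chi_2\leq\delta$, and $\psi\geq3\beta$ if $\chi_2=\delta$.

Apply Lemma \ref{cousin} to $z_i$, with $I=(a_2^M)$, $J=\fb_0$, $\fb=\fb_0^L$ and
\[
k=\big\lfloor(n\kappa o_2-i+3n\beta)/((L+1)m)\big\rfloor .
\]
Its hypothesis holds by the choice of the data. (If $\xi(I)\leq\xi(J)=0$, then $\xi(a_2)=\xi(y)=0$.) Choosing first $L$ and then $n$ large, we have $kLm\geq n\kappa o_2-i+n\beta$. The resulting $x_i$ has non-negative value at all valuations on $\cR'$, so it lies in $\cR$.

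At points of $\Sigma$ with $\xi(I)\leq\xi(J)$, we have $\xi(z_i)\geq n\kappa o_2-i-n\eta'$ and $\xi(z_i-x_i)\geq kLm$. At the other points of $\Sigma$, we have $\xi(x_i)\geq kLm$ and $\chi_2\geq\delta$, and \eqref{lip} gives $\xi(a_0^nz_i)\geq no_0+n\kappa o_2-i+n\kappa\delta$. This proves \eqref{approx}.

\medskip\noindent\emph{Step 5. A new filtration and its behavior under $\Tr$.}
For $g\in\cR[y]$, let $\nu(g)$ be the supremum of $\min_j(j(1+t_1)+\ord s_j)$ over all expressions $g=\sum y^js_j$ with $s_j\in\cR$. Let $Z\subseteq\cH$ be the compact set of points induced by semivaluations $\xi\geq\nu$ on $\cR[y]$. It contains $\xi^*$ and $(1+t_1)(\Sigma\cap U)$. The spectral radius in a commutative Banach ring is the maximum over the bounded multiplicative seminorms \cite[Theorem 1.3.1]{Ber}. Applied to the completion for $\exp(-\nu)$, this gives, for non-zero homogeneous $g\in\cR$,
\[
\ord_Z(g):=\min_{\xi\in Z}\xi(g)=\lim_k\nu(g^k)/k<\infty .
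\]

Let $\xi\in Z$ satisfy $\chi_2(\xi)\leq\beta/4$. Then $\chi_0(\xi)\leq\beta/4+\eta\leq\beta/2$. Take $n=q-1$ in Step 4. For $s\in\cR$ and $j=qj'-i$ with $0\leq i\leq n$, we have
\[
\Tr^e(a_2^{n\kappa}y^js)=y^{j'}\Big(\Tr^e(x_is)+a_0^{-1}\Tr^e\big(a_0^q(z_i-x_i)s\big)\Big).
\]
By \eqref{stable} and \eqref{approx}, the bracket has value at least $(n\kappa o_2-i-n\eta'+\ord s)/q-\alpha$ at $\xi$. Since $j'(1+t_1)-i/q\geq j(1+t_1)/q$, we obtain
\begin{equation}\label{trZ}
\xi\big(\Tr^e(a_2^{n\kappa}g)\big)\geq\big(\nu(g)+n\kappa o_2-n\eta'\big)/q-\alpha\qquad(g\in\cR[y]).
\end{equation}

Now let $b\in K[T_1^{\pm1}]$ be homogeneous with $\Tr^{e_0}(b)=1$, where $k=p^{e_0}-1$ is a multiple of $n_0$, and put $B=ba_2^{-k\kappa}$. Suppose that $g$ and $gB$ are non-zero homogeneous elements of $\cR$, and that $g$ has a minimizer on $Z$ with $\chi_2\leq\beta/4$. We claim that
\begin{equation}\label{incr}
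\ord_Z(gB)\leq\ord_Z(g)+k(\alpha-\kappa o_2).
\end{equation}
Indeed, for $e$ divisible by $e_0$ we have $g=\Tr^e\big(a_2^{n\kappa}g\,(g^kB)^{n/k}\big)$. Apply \eqref{trZ} at the minimizer, and let $e\to\infty$ and then $\eta'\to0$. This gives $\ord_Zg\geq\ord_Z(g^kB)/k+\kappa o_2-\alpha$. As $\ord_Z(g^kB)\geq(k-1)\ord_Zg+\ord_Z(gB)$, the claim follows.

\medskip\noindent\emph{Step 6. Extraction of the valuation.}
Let $\chi_*=\min_Z\chi_2\leq\chi_2(\xi^*)$. We first check that for $0\neq s\in R$, the points of $Z$ with $\xi(s)<\infty$ have values of $\chi_2$ arbitrarily close to $\chi_*$. By (c2), we have $\Tr^e(ss'/c^q)=1$ for some $e$ and $s'\in R$. Apply \eqref{incr} with $b$ a suitable power of $ss'/c^q$ and with $g=a_2^M$. A minimizer of $gB$ then has $\xi(s)<\infty$ and $\chi_2\leq\chi_*+O(1/M)$. Consequently, for any fixed non-zero homogeneous $g'\in\cR$, the minimizers of $a_2^Mg'$ on $Z$ have $\chi_2\to\chi_*$ as $M\to\infty$.

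Let $s_1,\dots,s_l\in R$ have non-zero trace, and put $b^{(j)}=s_j\Tr(s_j)^{-p}T_1^{p-1}$, so that $\Tr b^{(j)}=1$. Put $B_j=(b^{(j)})^{k/(p-1)}a_2^{-k\kappa}$, with $k$ as above. Choose a non-zero homogeneous $g'\in\cR$ that is divisible by all $s_j\Tr(s_j)$ and has $g'B_j\in\cR$ for all $j$. Let $\xi$ minimize $Y=a_2^Mg'\prod_j(g'B_j)$ on $Z$, with $M$ large. By \eqref{incr} applied to $g=Y/B_j$,
\[
\xi(B_j)\leq\ord_Z(Y)-\ord_Z(Y/B_j)\leq k(\alpha-\kappa o_2).
\]
That is, $\xi(b^{(j)})/(p-1)\leq\alpha+\kappa\chi_2(\xi)$ for all $j$. Let $M$ and the set $\{s_j\}$ grow, and take a cluster point $\xi\in Z$. It has $\chi_2(\xi)=\chi_*$, so it lies in $U$. By Lemma \ref{basic}(2) and \eqref{scale},
\[
\hA(\xi)\leq\alpha+\kappa\chi_*\leq\alpha+(1+2\eps)^3t_1 .
\]
Both $r(\xi)-1$ and $\gap(\xi)$ are at most $\chi_*/N\leq\eps t_1$. Hence $t=h(\xi)-\gap(\xi)$ satisfies $(1-\eps)t_1\leq t\leq\chi_*<\eps$, and $r(\xi)<1+t$. The last inequality provides the element $b$ of the statement.
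\end{proof}

\section{Quasi-$F$-splitting and anticanonical divisors}\label{S5}

For a functional $\varphi$ of type $(n,e)$ and $\xi=(v,\ell)\in\cV$, set $\hf_\varphi(\xi)=f_\varphi(v)+q\ell$. The following estimate involves no splitting hypothesis.

\begin{thm}\label{main}
Let $\gamma\in\bQ_{\geq0}$ satisfy $-\hA(\xi)\leq\gamma\,\xi(\hc)$ on $\cV$. Let $\varphi$ be a functional of type $(n,e)$ that maps $W_n\cO_X(q\Delta)$ into $\cO_X$. Then there is $\delta>0$ such that
\[
\hf_\varphi\leq\gamma\,(1+p^{-1}+\dots+p^{1-n})\,\rho-\delta\hA^+\quad\text{on }\cV .
\]
\end{thm}

\begin{proof}
Let $\lambda=\gamma(p^{-1}+\dots+p^{1-n})$. By induction on $n$, we have $\hf_{\varphi V}/p\leq\lambda\rho-\theta\hA^+$ for small $\theta>0$. (For $n=1$ we have $\varphi V=0$ and $\lambda=0$.) We take $\theta\leq1/2$ small enough for Proposition \ref{local}.

If $\Delta$ has coefficient $1-1/k$ along $P$, then $\ord_P\varphi(z)\geq\lfloor\ord_P(z)/q+1-1/k\rfloor$. As $\ord_P$ is discrete on $W_nK$, it follows that $\hf_\varphi<0$ at the corresponding divisorial point. The same holds at $(\mathrm{triv},-1)$. Up to scaling, only finitely many divisorial points have $\xi(\hc)>0$. So we may assume that
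\begin{equation}\label{div}
\hf_\varphi\leq-\theta\hA<0\quad\text{at all divisorial points with }\xi(\hc)>0 .
\end{equation}

Set $\alpha=1+\theta/4$ and $\Lambda=\hf_\varphi+\hA-\lambda\rho$, and define
\[
\Sigma=\{\xi\in\cV\mid\Lambda(\xi)=1,\ \hA(\xi)\leq\alpha\}.
\]
It suffices to show that $\Sigma$ is empty. Indeed, homogeneity then gives $\Lambda\leq\hA^+/\alpha$. Since $(-\hA)^+\leq\gamma\rho$, the theorem follows with $\delta=1-1/\alpha$.

Suppose $\Sigma\neq\emptyset$, and view it inside $\cX$ by setting $\tau=\lambda\rho$. Proposition \ref{local}(1) gives $\hf_\varphi\leq M\xi(\hc)-\theta\hA$ for a constant $M$. So $1\leq M\xi(\hc)+(1-\theta)\alpha$ on $\Sigma$, and $\inf_\Sigma\xi(\hc)>0$.

\medskip\noindent\emph{Local equations.}
Let $w\in\overline\Sigma$ be a triple with $\gap(w)<\theta/8$. By Proposition \ref{local}(2), there are $\sigma\in K$ and a neighborhood $U_w$ of $w$, in the space of all triples, on which $\tau>\lambda\rho(w)-\theta/8$ and
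\[
\hf_{\varphi-\varphi_\sigma}\leq\lambda\rho(w)-\theta\hA^++\theta/8
\]
wherever $\hA<\infty$. At points of $U_w$ with $\hA\leq1+\theta/2$, this gives $\hf_{\varphi-\varphi_\sigma}+\hA-\tau\leq1-\theta/4$. As $U_w$ meets $\Sigma$, we have $\sigma\neq0$. Put $y_w=\sigma^{-1}T_1^{1-q}T_2$, so that $\hf_{\varphi_\sigma}+\hA-\tau=\xi(y_w)$. The ultrametric inequality now shows:
\begin{equation}\label{eq}
\parbox{0.85\textwidth}{if $\xi\in U_w$, $\hA(\xi)\leq1+\theta/2$, and one of the numbers $\xi(y_w)$ and $\hf_\varphi(\xi)+\hA(\xi)-\tau$ is $\geq1$, then they are equal.}
\end{equation}
In particular $\xi(y_w)=1$ on $\Sigma\cap U_w$. By continuity $w(y_w)=1$, so $\Lambda(w)=1-\gap(w)$. By \eqref{div} and $(1-\theta)\alpha<1$, the point $w$ is not divisorial.

\medskip\noindent\emph{Reduction to $\Sigma_0=\Sigma\cap\Theta$.}
We claim that $\Sigma_0\neq\emptyset$ and that $\inf_{\Sigma_0}\xi(a)=\inf_\Sigma\xi(a)$ for all non-zero homogeneous $a\in S$. By considering $\hc a^k$ with $k\to\infty$, we may assume $a\in\hc S$. Let $0<\eta<\theta/16$. Choose $\xi\in\Sigma$ with $\xi(a)<\ord a+\eta$, and a homogeneous $b\in\cR$ with $\mu=\deg_2b>0$ and $\xi(b)<\mu\eta$. Every minimizer $w$ of $a^\mu b$ on $\overline\Sigma$ has $w(a)<\ord a+2\eta$ and $\gap(w)<2\eta$.

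Suppose all these minimizers have $\hA>0$. Then none is essential, and Proposition \ref{move} applies. For small $\eps$ it gives a triple $\xi=(v,\ell,\tau)$ with $\hA(\xi)\leq\alpha(1+t)$, and $\Lambda(\xi)=1+t$ by \eqref{eq}. Thus $(v,\ell,\lambda\rho(\xi))/(1+t)\in\Sigma$. As $\tau\leq\lambda\rho(\xi)$, we get $\xi\geq(1+t)\ord$ on $\cR$, contrary to the proposition.

So some minimizer $w$ has $\hA(w)\leq0$. Its underlying pair, divided by $1-\gap(w)$, lies in $\Sigma_0$. Letting $\eta\to0$ proves the claim.

\medskip\noindent\emph{The contradiction.}
On $\Theta$, the function $\rho=\xi(\hc)$ is continuous. So every triple $w\in\overline{\Sigma}_0$ has $\gap(w)=0$, and \eqref{eq} is available at $w$. Choose $k>0$ with $k,k\lambda\in\bZ$. We apply Proposition \ref{move} a second time, with the parameters $\lambda$ and $\alpha$ of Section \ref{S4} both replaced by $0$, so that the ring is $S[T_2]$. We use the set $\frac1k\Sigma_0$, the element $\hc$, and the functions
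\[
\big(\sigma^{-1}T_1^{1-q}\big)^k\,\hc^{-k\lambda}\,T_2 .
\]
No minimizer is essential, by \eqref{div}. After multiplying the resulting point by $k$, we obtain $\xi\in\cV$, an arbitrarily small $t>0$, and a homogeneous $b\in S$ with the following properties. The triple $(\xi,\lambda\xi(\hc))$ lies in some $U_w$ and takes the value $1+t$ on $y_w$. Moreover,
\[
\hA(\xi)\leq2kt\leq1,\qquad\xi(b)<(1+t)\inf_{\xi'\in\Sigma_0}\xi'(b).
\]
By \eqref{eq} and $\rho(\xi)\leq\xi(\hc)$, we have $\Lambda(\xi)\geq1+t$. Hence $\xi/\Lambda(\xi)\in\Sigma$, and its value on $b$ is smaller than the infimum over $\Sigma_0$. This contradicts the claim.
\end{proof}

\begin{cor}[Theorem \ref{B}(1)]\label{corB}
If $(X,\Delta)$ is quasi-$F$-split, then $A(v)\geq m(v)$ for every valuation $v$ on $R$. In particular, Theorem \ref{B} holds in case \emph{(1)}.
\end{cor}
\begin{proof}
A splitting extends by localization to a functional $\varphi$ of type $(n,1)$. Since $\varphi(1)=1$, we have $\hf_\varphi\geq-p\hA$. If $\gamma$ satisfies the hypothesis of Theorem \ref{main}, the theorem shows that $\gamma(p^{-1}+\dots+p^{-n})$ satisfies it too. This factor is less than $1$, and $\gamma=3$ is admissible by Lemma \ref{basic}(1). Iterating gives $\hA\geq0$ on $\cV$, which is the first assertion.

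For $0\neq x\in M_j$, the divisor $B=\frac1j\dv x-K_X-\Delta$ is effective, $K_X+\Delta+B\sim_\bQ0$, and $a(E,X,\Delta+B)+1=A(\ord_E)-\ord_E(x)/j$. The second assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}(2)]
We may assume $\dim X>0$. Let $L$ be a very ample multiple of $H$ and let $R=\bigoplus_{a\geq0}H^0(X,aL)s^a$. Away from the vertex, $\Spec R$ is a $\mathbb G_m$-torsor over $X$. Let $\Delta_R$ be the pullback of $\Delta$.

The ring $W_n(K(X)[s^{\pm1}])$ is graded by $\bZ[1/p]$, where $V^i[xs^a]$ has degree $a/p^i$. Given a splitting $\varphi$ of $(X,\Delta)$, set $\varphi_R([s]^{pa}z)=s^a\varphi(z)$ for $z\in W_nK(X)$, and $\varphi_R=0$ in degrees outside $p\bZ$. This is a functional of type $(n,1)$, because $x\mapsto[x]^p$ is additive modulo $p$. Checking in codimension one shows that it is a quasi-$F$-splitting of $(\Spec R,\Delta_R)$.

The difference $A(v)-m(v)$ does not depend on $\omega$, so we may compute it with $\omega_X\wedge\dlog s$, for a rational top form $\omega_X$ on $X$. The module $M_j$ is then spanned by the elements $xs^a$ for which $B=\frac1j(\dv x+aL)-K_X-\Delta$ is effective. For $t\in\bQ$ put
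\[
\psi(t)=\sup\{a(E,X,\Delta+B)+1\mid B\geq0,\ K_X+\Delta+B\sim_\bQ tL\}.
\]
This function is concave and non-decreasing. The valuation $\sum x_as^a\mapsto\min\{a\mid x_a\neq0\}$ has $A=0$. So Corollary \ref{corB} shows that $\psi(t)>-\infty$ for all $t>0$.

For $h\geq0$, the valuation
\[
\sum x_as^a\mapsto\min_a\big(\ord_Ex_a+a\ord_EL+ah\big)
\]
has $A=\ord_E(\omega_X)+1$, since it admits an orthogonal $p$-basis containing $s$. Corollary \ref{corB} therefore gives $\sup_t(\psi(t)-ht)\geq0$. Given $t_0>0$ with $\psi(t_0)<\infty$, let $h$ be the slope of a supporting line of $\psi$ at $t_0$. Then $\psi(t_0)\geq ht_0\geq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Write $A_E=a(E,X)+1>0$, and let $\fb(\cdot)$ denote base ideals. Let $G=K_X+(\dim X+1)H_0$ with $H_0$ very ample. For a big divisor $L$, the sheaf $\tau(\|L\|)\otimes\cO_X(L+G)$ is globally generated, and $\fb(iL)\subseteq\tau(\|L\|)^i$ for all $i$ \cite[\S\S3--4]{Mus}. Hence
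\[
\ord_E\fb(L+G)\leq\inf\{\ord_EB\mid0\leq B\sim_\bQ L\}.
\]

By Theorem \ref{B}, the divisor $-K_X+H/2$ is big, and the corresponding infimum is at most $A_E$ for every $E$. For a small rational $\eps>0$, we can write $-K_X+H=(1-\eps)(-K_X+H/2)+H'$ with $H'$ ample. Take $j$ large and divisible, so that $jH'-G$ is very ample. Then $\Gamma=j(-K_X+H)$ satisfies
\[
\ord_E\fb(\Gamma)\leq j(1-\eps)A_E\quad\text{for all }E .
\]

The multiplicities of the members of $|\Gamma|$ are bounded by some $M$. As $X$ is smooth, each member has order at most $MA_E$ along $E$. Let $r=h^0(X,\Gamma)$, and choose $\Gamma_1,\dots,\Gamma_N\in|\Gamma|$ such that any $r$ of them span. For each $E$, at most $r-1$ of them have order greater than $\ord_E\fb(\Gamma)$. So $B=\frac1{jN}\sum\Gamma_i$ satisfies
\[
\ord_EB\leq\Big(1-\eps+\frac{rM}{jN}\Big)A_E .
\]
For large $N$, the pair $(X,B)$ is klt, and $K_X+B\sim_\bQ H$.
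\end{proof}

\end{document}
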